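\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newcommand\ket[1]{{|#1\rangle}}
\newcommand\conc{\operatorname{conc}}
\newcommand\Lax{\mathsf{L}}
\newcommand\pa{\mathsf{a}}
\newcommand\pb{\mathsf{b}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\title{\sffamily Macdonald operators and large deviations of the currents in the multi-species ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
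We obtain the joint large deviation function of the currents in the multi-species ASEP on a large ring, for any number of species and any asymmetry. The cost of a joint fluctuation is a weighted area between the typical current--density curve and a concave curve through the observed currents. Equivalently, the generating function of the cumulants is given by a Maxwell construction on the Bernoulli entropy. It has first order transitions, at which the currents of different species lock together. The proof uses the classical limit of the Macdonald operators, which gives exact ground state eigenvalues of the current-counting transition matrix at finite size.
\end{abstract}

\section{Introduction}

The probability that a driven system sustains an atypical current decays exponentially in time. The rate of decay is one of the few candidates for a thermodynamic potential away from equilibrium \cite{Derrida07}, and the asymmetric simple exclusion process (ASEP) is the main model in which it can be computed. It was found by Bethe ansatz on a ring \cite{DerridaL98,LeeK99,Prolhac10}, and later with open boundaries \cite{deGierE11,GorissenLMV12}. Bodineau and Derrida \cite{BodineauD06} explained its large size behaviour through the entropy production of shocks, using the functional of Jensen and Varadhan \cite{Varadhan04}. For the totally asymmetric process on the line, the hydrodynamic large deviation principle behind this explanation was completed in \cite{QuastelT21}. Rate functions of the same entropic type govern the upper tail of the directed landscape \cite{DasDV24,DasT24}.

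These results on the ASEP concern a single conserved quantity. For the multi-species ASEP on a ring, the stationary state is well understood \cite{FerrariM07,ProlhacEM09,CantiniDGW15}. Its spectrum is described by nested Bethe equations \cite{AritaKSS09}, and fluctuations have been studied by this method for a defect particle and for two species \cite{DerridaE99,Cantini08}. To our knowledge, however, the joint large deviation function of the currents in a large system has been neither proved nor predicted. The theory of Jensen and Varadhan is formulated for scalar conservation laws, and does not supply it.

The aim of this paper is to compute this function. The answer is short. Let $J(\rho)=(p-q)\rho(1-\rho)$ be the typical current at density $\rho$, where $p>q$ are the hopping rates. Let $j(\rho)$ be the observed total current of the species of highest priority that together fill a fraction $\rho$ of the ring. We prove that the cost per unit time of the profile $j$ is
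\begin{equation}
    \cA(j)=\int_0^1\frac{J(\rho)-j(\rho)}{\rho(1-\rho)}\,d\rho
    \label{eq:area}
\end{equation}
if $j$ is concave and $j\le J$. The cost of any other profile diverges with the size of the ring. The Legendre transform of \eqref{eq:area} is obtained by adding a potential to the Bernoulli entropy and taking the concave envelope, as in the Maxwell construction of equilibrium thermodynamics. The precise statements are Theorems~\ref{thm:main} and~\ref{thm:ldp}.

Our starting point is the work of Finn and Vanicat \cite{FinnV17}. They conjectured that the generating function of the cumulants of the current in the open ASEP is a limit of Koornwinder polynomials. They also observed that in this limit the shifts in the Koornwinder operator become multiplication operators. We apply this observation to the whole family of Macdonald operators, and use it in the opposite direction: we choose the multipliers first, and then find the fugacities to which they belong. These are the eigenvalues of an $N\times N$ matrix, where $N$ is the size of the ring. That such a matrix exists is an instance of the known duality between spin chains and the classical Ruijsenaars--Schneider system \cite{GorskyZZ14,BeketovLZZ16}. What is new here is a choice of multipliers for which we can identify the ground state and pass to the limit, and a comparison argument that extends the result to all fugacities. We treat only the ring, and the multi-species problem with reservoirs remains open.

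The next two subsections recall the model and the Hecke algebra. In section~\ref{sec:lax} we relate the ground state eigenvalue to the $N\times N$ matrix. In section~\ref{sec:solutions} we analyse this matrix for rational multipliers. The large deviation function is derived in section~\ref{sec:currents}, and two estimates are deferred to the appendices.

\subsection{The multi-species ASEP and current fluctuations}

We consider a ring of $N\ge3$ sites, carrying one particle of each of the species $0,1,\ldots,N-1$. A configuration is written $\ket{\sigma_1\ldots\sigma_N}$. The contents of sites $i$ and $i+1$ (modulo $N$) are exchanged with rate $p$ if $\sigma_i<\sigma_{i+1}$, and with rate $q$ otherwise. We assume $0\le q<p$ and put $t=q/p$.

If the species $0,\ldots,k-1$ are regarded as particles and the others as holes, we see an ordinary ASEP with $k$ particles, which we call \emph{level} $k$. A system with $r+1$ species of arbitrary multiplicities is obtained by keeping only $r$ of the levels. Let $Q_k(T)$ be the net number of particles of level $k$ that pass from site $N$ to site $1$ up to time $T$.

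To count the currents, we multiply the off-diagonal entry for each exchange between sites $N$ and $1$ by $\xi_{\sigma_N}/\xi_{\sigma_1}$. This gives a deformed transition matrix $M(\xi)$, which depends only on the ratios of the fugacities $\xi_k$. Positive fugacities are parameterised by a potential $U$:
\begin{equation*}
    \log\xi_k=U_{k+1}-U_k,\qquad U_0=U_N=0 .
\end{equation*}
We say that $U$ is $L$-Lipschitz if $|U_{k+1}-U_k|\le L$ for all $k$. The Perron--Frobenius eigenvalue of $M(\xi)$ is simple, and is the generating function of the joint cumulants:
\begin{equation}
    \Lambda_N[U]=\lim_{T\to\infty}\frac1T\log\mathbb{E}\exp\Big(\sum_{k=1}^{N-1}\theta_kQ_k(T)\Big),
    \qquad \theta_k=2U_k-U_{k-1}-U_{k+1}.
    \label{eq:scgf}
\end{equation}
In particular it is convex in $U$.

Conjugation by the diagonal matrix $\prod_i\xi_{\sigma_i}^{i/N}$ spreads the deformation evenly, so that every exchange carries the factor $(\xi_{\sigma_i}/\xi_{\sigma_{i+1}})^{1/N}$. The eigenvalue lies between the extreme column sums. This gives
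\begin{equation}
    |\Lambda_N[U]|\le Np\,(e^{2L/N}-1)\quad\text{for $L$-Lipschitz $U$},
    \qquad
    \Lambda_N[N\mathbf{1}]\le4pe^2,
    \label{eq:apriori}
\end{equation}
where $\mathbf{1}=(0,1,\ldots,1,0)$. For the second bound, note that only species $0$ and $N-1$ are deformed, so at most four bonds contribute.

Until section~\ref{sec:currents} we assume $0<t\le t_0$ for a fixed $t_0<1$. Constants are uniform in $t$ unless we say otherwise, and this will cover the case $q=0$.

\subsection{Hecke algebra}

The affine Hecke algebra $\cH$ of $GL_N$ is generated by $T_1,\ldots,T_{N-1}$ and $\pi^{\pm1}$. The $T_i$ satisfy the braid relations, and
\begin{equation*}
    (T_i-1)(T_i+t)=0,\qquad \pi T_i=T_{i+1}\pi\quad(i\le N-2),\qquad \pi^2T_{N-1}=T_1\pi^2 .
\end{equation*}
We put $T_0=\pi T_{N-1}\pi^{-1}$ and
\begin{equation*}
    Y_i=t^{i-1}T_{i-1}^{-1}\cdots T_1^{-1}\,\pi\,T_{N-1}\cdots T_i,\qquad 1\le i\le N .
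\end{equation*}
For $\gamma=(\gamma_0,\ldots,\gamma_{N-1})\in(\mathbb{C}^*)^N$, the principal series module $\mathcal{I}(\gamma)$ is the module freely generated by a joint eigenvector of $Y_1,\ldots,Y_N$ with eigenvalues $\gamma$. We use two standard facts.
\begin{enumerate}
\item[(H1)] The $Y_i$ commute. The products $T_wY^\lambda$, with $w\in S_N$ and $\lambda\in\mathbb{Z}^N$, form a basis of $\cH$. The symmetric Laurent polynomials in the $Y_i$ are central \cite{Lusztig89}.
\item[(H2)] The composition factors of $\mathcal{I}(\gamma)$, with their multiplicities, do not depend on the order of the $\gamma_k$ \cite{Rogawski85}.
\end{enumerate}

The algebra acts on configurations as follows. On sites $i,i+1$, and for $a<b$,
\begin{equation*}
    T_i\ket{ab}=\ket{ba},\qquad T_i\ket{ba}=t\ket{ab}+(1-t)\ket{ba},
\end{equation*}
while $\pi\ket{\sigma_1\ldots\sigma_N}=\xi_{\sigma_N}\ket{\sigma_N\sigma_1\ldots\sigma_{N-1}}$. Then $M(\xi)$ is the image of
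\begin{equation*}
    \mathsf{H}=p\sum_{i=0}^{N-1}(T_i-1).
\end{equation*}
Applied to $\ket{0\,1\ldots N-1}$, the operator $Y_{k+1}$ carries species $k$ once around the ring, and so multiplies this vector by
\begin{equation}
    \gamma_k=t^k\xi_k .
    \label{eq:gamma}
\end{equation}
The $T_w$ send this vector to the $N!$ configurations. The representation is therefore $\mathcal{I}(\gamma)$. From now on we write $M_\gamma$ for $M(\xi)$. For positive $\gamma$ we write $\Lambda(\gamma)$ for its Perron--Frobenius eigenvalue, and $\gamma(U)$ for the point \eqref{eq:gamma} given by a potential $U$.

\section{The deformed ground state and a classical Lax matrix}
\label{sec:lax}

\subsection{Symmetry and monotonicity}

By (H2), $\Lambda(\gamma)$ is a symmetric function of the $\gamma_k$. This is the multi-species form of the Gallavotti--Cohen symmetry. A symmetric convex function is monotone for the majorisation order. It follows that $\Lambda_N$ is essentially an increasing function of the potential, although it is not monotone in the fugacities.

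\begin{lemma}
\label{lem:compare}
For every $L$ there is a constant $K_L$ such that the following holds for large $N$. If $U$ and $U'$ are $L$-Lipschitz, and $U_k\le U'_k+h$ for all $k$, with $0\le h\le N/4$, then
\begin{equation*}
    \Lambda_N[U]\le\Lambda_N[U']+K_L\frac{h+1}{N}.
\end{equation*}
The Lipschitz assumption on $U$ may be dropped if $\gamma(U)$ is non-increasing.
\end{lemma}
\begin{proof}
The first $k$ entries of $\log\gamma(U)$ sum to $\binom k2\log t+U_k$. Exchanging $m$ of them for later entries raises this sum by at most $2Lm-m^2\log(1/t)$, hence by at most $K=L^2/\log(1/t_0)$. If $\gamma(U)$ is non-increasing, the sum is not raised at all. Thus $\log\gamma(U)$ is majorised by $\log\gamma(U'+(h+K)\mathbf{1})$. With $\varepsilon=(h+K)/N\le1/2$, majorisation and convexity give
\begin{equation*}
    \Lambda_N[U]\le\Lambda_N[U'+\varepsilon N\mathbf{1}]
    \le(1-\varepsilon)\Lambda_N\Big[\frac{U'}{1-\varepsilon}\Big]+\varepsilon\Lambda_N[N\mathbf{1}].
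\end{equation*}
By \eqref{eq:apriori}, the convex function $c\mapsto\Lambda_N[cU']$ is bounded on $[0,3]$ uniformly in $N$. It is therefore uniformly Lipschitz on $[1,2]$, and the claim follows.
\end{proof}

\subsection{The Lax matrix}

Let $F(w)=(1+w)^N$, and identify $\mathbb{C}[w]/(F)$ with the space $V$ of polynomials of degree less than $N$.

\begin{definition}
Let $f$ be analytic and non-zero at $w=-1$. Let $f(X)$ be multiplication by $f$ modulo $F$, and let $(DP)(w)=P(tw)$ for $P\in V$. We define
\begin{equation*}
    \Lax_f=f(X)D,\qquad \mathsf{E}_f=(p-q)\frac{f'(-1)}{f(-1)} .
\end{equation*}
\end{definition}

The polynomial $\det(1+z\Lax_f)$ is the limit, as all $x_i\to-1$, of
\begin{equation*}
    \det\big[x_i^{j}\,(1+zt^jf(x_i))\big]\big/\det\big[x_i^j\big],\qquad 1\le i\le N,\quad 0\le j<N .
\end{equation*}
This is the generating function of the Macdonald operators \cite[Ch.~VI, \S3]{Macdonald95}, with the shift of $x_i$ replaced by the multiplier $f(x_i)$.

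\begin{theorem}
\label{thm:lax}
Let $\gamma$ be the list of eigenvalues of $\Lax_f$.
\begin{enumerate}
\item[(i)] $\mathsf{E}_f$ is an eigenvalue of $M_\gamma$, and $\operatorname{Re}\mathsf{E}_f\le\Lambda(|\gamma_0|,\ldots,|\gamma_{N-1}|)$.
\item[(ii)] Suppose that $f$ is joined to the constant $1$ by a continuous family along which all eigenvalues of $\Lax_f$ are real and positive. Then $\Lambda(\gamma)=\mathsf{E}_f$.
\end{enumerate}
\end{theorem}

The proof extracts $\Lax_f$ from the operator $Y_1$, in the manner of \cite{Chalykh19}. The continuity argument in (ii) goes back to \cite{YangY66}.

\begin{proof}
Let $\cH$ act on germs of analytic functions at $x_*=(-1,\ldots,-1)$ by
\begin{equation*}
    T_i=1+\frac{x_i-tx_{i+1}}{x_i-x_{i+1}}(s_i-1),\qquad
    (\pi\varphi)(x)=f(x_1)\,\varphi(x_2,\ldots,x_N,x_1),
\end{equation*}
where $s_i$ exchanges $x_i$ and $x_{i+1}$. The $T_i$ are the Demazure--Lusztig operators, and the relations involving $\pi$ are immediate. This action commutes with multiplication by symmetric functions. At $x_*$ we have
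\begin{equation*}
    (T_i-1)\varphi=(1-t)(\partial_i-\partial_{i+1})\varphi\quad(1\le i<N),\qquad
    (T_0-1)\varphi=(1-t)\Big(\partial_N-\partial_1+\frac{f'(-1)}{f(-1)}\Big)\varphi .
\end{equation*}
The derivatives cancel in the sum, so $(\mathsf{H}\varphi)(x_*)=\mathsf{E}_f\,\varphi(x_*)$.

If $z$ is a symmetric Laurent polynomial in the $Y_i$, then $z\cdot1$ is fixed by $T_1,\ldots,T_{N-1}$, and hence is a symmetric function. Evaluating it at $x_*$ defines a character $z\mapsto z(\tilde\gamma)$, for some $\tilde\gamma\in(\mathbb{C}^*)^N$. The functional $\Phi(h)=(h\cdot1)(x_*)$ on $\cH$ satisfies
\begin{equation*}
    \Phi(1)=1,\qquad\Phi(\mathsf{H}h)=\mathsf{E}_f\Phi(h),\qquad\Phi(zh)=z(\tilde\gamma)\Phi(h).
\end{equation*}
So $\mathsf{E}_f$ is an eigenvalue of $\mathsf{H}$ on the quotient of $\cH$ by the relations $z=z(\tilde\gamma)$, which is finite dimensional by (H1). It is then an eigenvalue on a simple module with this central character. Such a module contains a joint eigenvector of the $Y_i$, so it is a quotient of the principal series for some ordering of $\tilde\gamma$. By (H2), $\mathsf{E}_f$ is an eigenvalue of $M_{\tilde\gamma}$.

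We now show that $\tilde\gamma=\gamma$ up to order. We work modulo the ideal generated by the symmetric functions vanishing at $x_*$. The functions of $w=x_1$ alone then form a copy of $V$. From
\begin{equation*}
    T_i\frac{x_i}{x_i-y}=\frac{x_i-ty}{x_i-y}\,\frac{x_{i+1}}{x_{i+1}-y}
\end{equation*}
we get
\begin{equation*}
    Y_1\frac{x_1}{x_1-y}=f(x_1)\,\frac{x_1}{x_1-ty}\prod_{i=1}^N\frac{x_i-ty}{x_i-y}.
\end{equation*}
In terms of $v_y=(1+y)^Nw/(w-y)$, this reads $Y_1v_y=fv_{ty}$. The $v_y$ with $y$ near $0$ span $V$, so $Y_1$ preserves $V$. Consider the non-degenerate pairing $\langle P,P'\rangle=\operatorname{Res}_{w=-1}PP'/(wF)$. It satisfies $\langle P,v_y\rangle=-P(y)$ for $P\in V$. Hence the transpose of $Y_1$ on $V$ is $Df(X)$, which has spectrum $\gamma$.

On the other hand $\prod_k(Y_1-\tilde\gamma_k)$ annihilates $1=v_0$, because $\prod_i(Y_1-Y_i)=0$. Thus $\tilde\gamma=\gamma$ whenever $v_0$ is cyclic for $Y_1$ on $V$. This is the case for $f=1/w$: if $P\in V$ has a zero of exact order $m$ at the origin, then $(Df(X))^mP$ does not vanish there. It is therefore the case for generic $f$. The elementary symmetric functions of both $\gamma$ and $\tilde\gamma$ are polynomials in the Taylor coefficients of $f$, so they agree for all $f$.

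The matrices $M_\gamma$ and $M_{|\gamma|}$ have the same diagonal, and their off-diagonal entries have the same moduli. This gives the inequality in (i). For (ii), note that at $f=1$ we have $\gamma_k=t^k$ and $\mathsf{E}_f=0=\Lambda(\gamma)$. Along the family, $\mathsf{E}_f$ is a continuously varying eigenvalue. It cannot leave the Perron--Frobenius eigenvalue, since the latter stays simple.
\end{proof}

\section{Construction of solutions}
\label{sec:solutions}

We attach a multiplier to each family of disjoint intervals of densities,
\begin{equation*}
    0<\alpha_1\le\beta_1<\alpha_2\le\beta_2<\cdots<\alpha_n\le\beta_n<1 .
\end{equation*}
With $A_i=\alpha_i/(1-\alpha_i)$ and $B_i=\beta_i/(1-\beta_i)$, we take
\begin{equation}
    f=\frac{\pa}{\pb},\qquad \pa(w)=\prod_{i=1}^n(w-A_i),\qquad\pb(w)=\prod_{i=1}^n(w-B_i).
    \label{eq:f}
\end{equation}
Then
\begin{equation}
    \mathsf{E}_f=-(p-q)\sum_{i=1}^n(\beta_i-\alpha_i).
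    \label{eq:Ef}
\end{equation}
The intervals are fixed as $N\to\infty$. For a given index $k$ we write
\begin{equation*}
    w_k=\frac{k}{N-k},\qquad \psi(x)=\log(1+x)-\frac kN\log x .
\end{equation*}
The function $\psi$ decreases on $(0,w_k]$ and increases on $[w_k,\infty)$.

\subsection{Short intervals}

Choose radii $0<R_0<A_1$, $B_i<R_i<A_{i+1}$ and $R_n>B_n$. Put
\begin{equation*}
    i(k)=1+\#\{1\le j<n:R_j<w_k\},\qquad \lambda_i=\prod_{j>i}\frac{A_j}{B_j}.
\end{equation*}

\begin{proposition}
\label{prop:short}
Suppose that $B_i\le e^\delta A_i$ for all $i$, where $\delta>0$ and $t_0e^{5\delta}<1$. For large $N$, the eigenvalues of $\Lax_f$ are real and positive, they satisfy
\begin{equation*}
    e^{-2\delta}<\frac{\gamma_k}{\lambda_{i(k)}t^k}<e^{2\delta},\qquad0\le k<N,
\end{equation*}
and $\Lambda(\gamma)=\mathsf{E}_f$.
\end{proposition}

\begin{proof}
We deform $f$ to $1$ by letting each $B_j$ decrease to $A_j$, keeping the $A_j$ and $R_j$ fixed. We claim that for large $N$, none of the points $\lambda_{i(k)}t^ke^{\pm2\delta}$ is an eigenvalue at any stage of this deformation.

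The claim implies the proposition. For large $N$ we have $i(k+1)\le i(k)+1$, so the $N$ intervals bounded by these points are disjoint. At $f=1$ each of them contains one simple eigenvalue, and the characteristic polynomial changes sign across it. By the claim these sign changes persist. Each interval therefore always contains an eigenvalue, and Theorem~\ref{thm:lax}(ii) applies.

Suppose that the claim fails along a sequence $N\to\infty$. We may assume that $t$ and the $B_j$ converge, and that $i=i(k)$ and $y=e^{\pm2\delta}$ are constant. Let $P\in V$ be a real eigenvector with eigenvalue $zt^k$, where $z=\lambda_iy$, and put $Z(w)=t^kw^{-k}P(w)$. The eigenvalue equation becomes
\begin{equation}
    \pa(w)Z(tw)-z\,\pb(w)Z(w)=w^{-k}F(w)C(w),
    \label{eq:Z}
\end{equation}
for some real polynomial $C$ of degree less than $n$. We write $\|Z\|_r=\sum_l|Z_l|r^l$ for Laurent series. This norm is submultiplicative and convex in $\log r$, and $\|w^{-k}F\|_r=e^{N\psi(r)}$. Below, $K$ and $c$ are positive constants independent of $N$.

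\medskip\noindent\emph{Step 1: a bound between the intervals.}
With $(x)_\infty=\prod_{\nu\ge0}(1-t^\nu x)$, define
\begin{equation*}
    g_j^-(w)=\frac{(tB_j/w)_\infty}{(tA_j/w)_\infty},\qquad g_j^+(w)=\frac{(w/A_j)_\infty}{(w/B_j)_\infty}.
\end{equation*}
These satisfy
\begin{equation}
    \frac{g_j^-(tw)}{g_j^-(w)}=\frac{w-B_j}{w-A_j},\qquad
    \frac{g_j^+(tw)}{g_j^+(w)}=\frac{A_j}{B_j}\,\frac{w-B_j}{w-A_j}.
    \label{eq:g}
\end{equation}
Let $m\in\{i-1,i\}$ and $g=\prod_{j\le m}g_j^-\prod_{j>m}g_j^+$. The norms $\|g^{\pm1}\|_r$ are bounded for $tR_m\le r\le R_m$. By \eqref{eq:g}, the function $H=Z/g$ satisfies
\begin{equation*}
    \lambda_mH(tw)-zH(w)=\frac{w^{-k}FC}{\pb g}\qquad\text{on }|w|=R_m .
\end{equation*}
Since $\delta\le|\log(z/\lambda_m)|\le3\delta$, we have $|\lambda_mt^l-z|\ge c\max(1,t^l)$ for all $l\in\mathbb{Z}$. We can therefore solve for the Laurent coefficients of $H$. If $C=0$ this gives $Z=0$, which is excluded. So we may normalise the largest coefficient of $C$ to have modulus $1$, and we obtain
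\begin{equation}
    \|Z\|_r\le Ke^{N\psi(R_m)},\qquad tR_m\le r\le R_m,\quad m\in\{i-1,i\}.
    \label{eq:gapbound}
\end{equation}

\medskip\noindent\emph{Step 2: the zeros of $C$.}
Let $m<i$ and $R=R_{i-1}$, so that $A_m<R<w_k$. We show that
\begin{equation}
    \|Z\|_{A_m}\le Ke^{N\psi(A_m)-cN}.
    \label{eq:small}
\end{equation}
If $A_m\ge tR$, this follows from \eqref{eq:gapbound}. Otherwise $t$ is bounded below. We may then fix $r<A_m$ such that $r/t\ge A_m+c$, and such that the radii $rt^{-\nu}$, $\nu\ge1$, stay away from the $A_j$. At each such radius $r'\le R$, dividing \eqref{eq:Z} by $\pa$ gives
\begin{equation*}
    \|Z\|_{tr'}\le K\big(\|Z\|_{r'}+e^{N\psi(r')}\big).
\end{equation*}
We start from the radius that lies in $(tR,R]$, and iterate a bounded number of times. This gives $\|Z\|_r\le Ke^{N\psi(r/t)}$. Since $\|Z\|_{A_m}\le\max(\|Z\|_r,\|Z\|_R)$, we obtain \eqref{eq:small}. Putting $w=A_m$ in \eqref{eq:Z} now shows that $C(A_m)\to0$.

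Next let $m>i$ and $R=R_i$, so that $w_k\le R<B_m$. We show that $\|Z\|_{tB_m}\le Ke^{N\psi(B_m)-cN}$. If $tB_m\le R$, this follows from \eqref{eq:gapbound}. Otherwise fix $r\in(tB_m,B_m)$ such that the radii $rt^\nu$, $\nu\ge0$, stay away from the $B_j$. Dividing \eqref{eq:Z} by $\pb$ and iterating outwards gives $\|Z\|_r\le Ke^{N\psi(r)}$, and we conclude by convexity as before. Putting $w=B_m$ in \eqref{eq:Z} shows that $C(B_m)\to0$.

Since $\deg C<n$, after passing to a subsequence and possibly changing the sign of $P$, we have
\begin{equation}
    C(w)-c_0\prod_{m<i}(w-A_m)\prod_{m>i}(w-B_m)\to0\qquad\text{for some }c_0>0 .
    \label{eq:Climit}
\end{equation}

\medskip\noindent\emph{Step 3: a positive functional.}
Write $A=A_i$ and $B=B_i$. Now take $g=\prod_{j<i}g_j^-\prod_{j>i}g_j^+$. Then $H=Z/g$ is analytic on $tR_{i-1}\le|w|\le R_i$, and
\begin{equation}
    (w-A)H(tw)-y(w-B)H(w)=w^{-k}FG,\qquad G=\frac{C}{\lambda_i\,g\prod_{j\ne i}(w-B_j)} .
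    \label{eq:one}
\end{equation}
The function $G$ is analytic and uniformly bounded on $R_{i-1}\le|w|\le R_i$. By \eqref{eq:Climit}, $G(A)\ge c$ and $G(B)\ge c$ for large $N$. Define $m_l$, for $l\in\mathbb{Z}$, by
\begin{equation*}
    m_0=1,\qquad\frac{m_{l+1}}{m_l}=\frac{At^l-yB}{t^l-y}.
\end{equation*}
For $y=e^{2\delta}$, the numerator and denominator are both positive when $l<0$, and both negative when $l\ge0$. For $y=e^{-2\delta}$, they are both positive when $l\le0$, and both negative when $l>0$. The ratio is $B+O(t_0^l)$ as $l\to+\infty$, and $A+O(t_0^{|l|})$ as $l\to-\infty$. As $A\le B$, it follows that
\begin{equation}
    c\,(A^l+B^l)\le m_l\le K(A^l+B^l).
    \label{eq:ml}
\end{equation}
The functional $w^l\mapsto m_l$ annihilates the left side of \eqref{eq:one}, with all sums converging absolutely. Hence
\begin{equation}
    \sum_l\binom{N}{k+l}\widetilde m_l=0,\qquad\text{where }\widetilde m_l=\sum_jG_jm_{l+j}.
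    \label{eq:zero}
\end{equation}
The ratio $\widetilde m_l/m_l$ is bounded. Uniformly in $N$, it tends to $G(B)$ as $l\to+\infty$ and to $G(A)$ as $l\to-\infty$. So $\widetilde m_l\ge cm_l$ outside a fixed finite set of $l$.

By \eqref{eq:ml}, the weights $\binom{N}{k+l}m_l$ are comparable to a positive combination of two binomial distributions, with parameters $\alpha_i$ and $\beta_i$. A fixed finite set carries only a fraction $O(N^{-1/2})$ of their total. The sum in \eqref{eq:zero} is therefore positive for large $N$. This contradiction proves the claim.
\end{proof}

\subsection{Long intervals}

For long intervals we do not know that the eigenvalues of $\Lax_f$ are real. By Theorem~\ref{thm:lax}(i), a bound on their moduli will be enough. We introduce the Bernoulli entropy and its tangent lines,
\begin{equation*}
    S(\rho)=-\rho\log\rho-(1-\rho)\log(1-\rho),\qquad
    S_\alpha(\rho)=-\rho\log\alpha-(1-\rho)\log(1-\alpha).
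\end{equation*}
To a family of intervals we attach the potential
\begin{equation}
    u_0=\sum_{i=1}^n\max(S_{\alpha_i},S_{\beta_i})+(\text{affine function}),\qquad u_0(0)=u_0(1)=0 .
    \label{eq:u0}
\end{equation}

\begin{proposition}
\label{prop:long}
Let $\alpha_i<\beta_i$ for all $i$. Suppose either that $t\to0$ as $N\to\infty$, or that $t$ is fixed and no ratio $A_i/A_j$ or $B_i/B_j$ with $i\ne j$ lies in $t^{\mathbb{Z}}$. Order the eigenvalues of $\Lax_f$ by decreasing modulus, and let $U$ be the potential for which $\gamma(U)$ is proportional to $|\gamma|$. Then, uniformly in $k$,
\begin{equation*}
    U_k\le Nu_0(k/N)+O(\log N).
\end{equation*}
\end{proposition}

The proof is a determinant estimate, which we give in Appendix~\ref{app:det}.

\section{Current fluctuations and the Maxwell construction}
\label{sec:currents}

We now allow any $0\le q<p$. We write $\conc g$ for the least concave majorant of a function $g$ on $[0,1]$. We also use the Green function
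\begin{equation*}
    G_\rho(x)=\min(x,\rho)\big(1-\max(x,\rho)\big),\qquad -G_\rho''=\delta_\rho .
\end{equation*}
Note that $2(p-q)\int_0^1G_\rho=J(\rho)$ and $2\int_0^1S=1$.

\subsection{The generating function}

\begin{theorem}
\label{thm:main}
Let $u$ be a Lipschitz function on $[0,1]$ with $u(0)=u(1)=0$. Let $U^{(N)}$ be $L$-Lipschitz potentials, for some fixed $L$, such that $\max_k|U^{(N)}_k/N-u(k/N)|\to0$. Then
\begin{equation*}
    \lim_{N\to\infty}\Lambda_N[U^{(N)}]=\cE(u):=2(p-q)\int_0^1\big(\conc(u+S)-S\big)\,d\rho .
\end{equation*}
\end{theorem}

\begin{proof}
If $q=0$, we replace it by a positive $q_N\to0$, chosen so small that $\Lambda_N[U]$ changes by at most $1/N$ for all $N$-Lipschitz $U$. All results of sections~\ref{sec:lax} and~\ref{sec:solutions} apply to such a sequence.

By \eqref{eq:apriori}, Lemma~\ref{lem:compare} and a diagonal argument, every sequence of sizes has a subsequence along which $\Lambda_N[U^{(N)}]$ converges for all $u$ and $U^{(N)}$ as in the statement. The limit $\Lambda_\infty(u)$ depends only on $u$. It is convex and non-decreasing, and it is continuous for the uniform norm on each set of $L$-Lipschitz functions. We must show that $\Lambda_\infty=\cE$.

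\medskip\noindent\emph{Upper bound.}
We first treat concave potentials. In Appendix~\ref{app:oneblock} we show that
\begin{equation}
    \Lambda_\infty(\theta G_\rho)\le\theta J(\rho),\qquad\theta\ge0 .
    \label{eq:positive}
\end{equation}
By convexity,
\begin{equation*}
    \Lambda_\infty(u+\theta G_\rho)\le(1-\varepsilon)\Lambda_\infty\Big(\frac{u}{1-\varepsilon}\Big)+\varepsilon\Lambda_\infty\Big(\frac{\theta G_\rho}{\varepsilon}\Big),
\end{equation*}
and letting $\varepsilon\to0$ gives $\Lambda_\infty(u+\theta G_\rho)\le\Lambda_\infty(u)+\theta J(\rho)$. A concave Lipschitz function $v$ vanishing at $0$ and $1$ is the uniform limit of its piecewise linear interpolants, which are non-negative combinations of the $G_\rho$. Thus
\begin{equation}
    \Lambda_\infty(u+v)\le\Lambda_\infty(u)+2(p-q)\int_0^1v .
    \label{eq:concave}
\end{equation}

Next fix $\varepsilon\in(0,1/2)$. Let $S^\varepsilon$ be the function vanishing at $0$ and $1$ whose derivative equals $S'$ on $[\varepsilon,1-\varepsilon]$, and is continued as a constant on either side. For small $\delta$, choose intervals with $\alpha_1=\varepsilon$, $\beta_n=1-\varepsilon$, and
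\begin{equation*}
    \log(B_i/A_i)\le\delta,\qquad\sum_{i<n}\log(A_{i+1}/B_i)\le\delta .
\end{equation*}
Since $\log w_k=-S'(k/N)$, Proposition~\ref{prop:short} gives
\begin{equation*}
    \log(\gamma_k/t^k)=-(S^\varepsilon)'(k/N)+\text{const}+O(\delta),
\end{equation*}
together with $\Lambda(\gamma)=-(p-q)(1-2\varepsilon)+O(\delta)$. The potential of this $\gamma$ is within $O(\delta N)$ of $-NS^\varepsilon(k/N)$, and its Lipschitz constant is bounded in terms of $\varepsilon$ only. Using Lemma~\ref{lem:compare} and letting $\delta\to0$, we find
\begin{equation}
    \Lambda_\infty(-S^\varepsilon)=-(p-q)(1-2\varepsilon).
    \label{eq:critical}
\end{equation}
For general $u$ we have $u\le-S^\varepsilon+\conc(u+S^\varepsilon)$. Monotonicity, \eqref{eq:concave} and \eqref{eq:critical} give
\begin{equation*}
    \Lambda_\infty(u)\le-(p-q)(1-2\varepsilon)+2(p-q)\int_0^1\conc(u+S^\varepsilon).
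\end{equation*}
As $\varepsilon\to0$, $S^\varepsilon\to S$ uniformly. Hence $\Lambda_\infty\le\cE$.

\medskip\noindent\emph{Lower bound.}
Take a family of intervals as in Proposition~\ref{prop:long}, with potential $u_0$. For a function $g$, let $\Pi g$ be obtained from $g$ by linear interpolation across each $[\alpha_i,\beta_i]$.

On $[\alpha_i,\beta_i]$, the function $S+\max(S_{\alpha_i},S_{\beta_i})$ is tangent to the line $S_{\alpha_i}+S_{\beta_i}$ at both ends, and lies strictly below it in between. So $v_0=\Pi(u_0+S)$ is continuously differentiable on $(0,1)$. Its second derivative is $0$ on the intervals and $-1/(\rho(1-\rho))$ elsewhere. It follows that $v_0=\conc(u_0+S)$, and
\begin{equation*}
    2\int_0^1v_0=-\int_0^1\rho(1-\rho)v_0''=1-\sum_i(\beta_i-\alpha_i).
\end{equation*}
Comparing with \eqref{eq:Ef}, we see that
\begin{equation}
    \cE(u_0)=\mathsf{E}_f .
    \label{eq:match}
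\end{equation}
Theorem~\ref{thm:lax}(i), Proposition~\ref{prop:long} and Lemma~\ref{lem:compare} now give $\Lambda_\infty(u_0)\ge\cE(u_0)$.

Let $u$ be arbitrary and put $\varphi=u-u_0$. Recall that $\conc g(\rho)$ is the maximum of $\int g\,d\mu$ over probability measures $\mu$ on $[0,1]$ with mean $\rho$. For $g=u_0+S$ the maximiser is unique: it is supported on $\{\alpha_i,\beta_i\}$ if $\rho\in(\alpha_i,\beta_i)$, and is $\delta_\rho$ otherwise. By compactness, the derivative of $\conc(u_0+S-\varepsilon\varphi)(\rho)$ at $\varepsilon=0$ is therefore $-\Pi\varphi(\rho)$. The difference quotients are bounded by $\max|\varphi|$. Convexity of $\Lambda_\infty$, the upper bound and dominated convergence then give
\begin{align*}
    (1+\varepsilon)\cE(u_0)&\le(1+\varepsilon)\Lambda_\infty(u_0)\le\varepsilon\Lambda_\infty(u)+\Lambda_\infty(u_0-\varepsilon\varphi)\\
    &\le\varepsilon\Lambda_\infty(u)+\cE(u_0)-2\varepsilon(p-q)\int_0^1\Pi\varphi+o(\varepsilon).
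\end{align*}
Letting $\varepsilon\to0$, we obtain
\begin{equation*}
    \Lambda_\infty(u)\ge2(p-q)\int_0^1\big(\Pi(u+S)-S\big).
\end{equation*}
The set where $\conc(u+S)>u+S$ is a countable union of open intervals, and $\conc(u+S)$ is the linear interpolation of $u+S$ across them. We keep finitely many of them, and shrink these slightly so that Proposition~\ref{prop:long} applies. This brings the right side arbitrarily close to $\cE(u)$.
\end{proof}

\subsection{The large deviation function}

Let $\cC$ be the set of concave functions $j$ on $[0,1]$ with $0\le j\le J$. These functions are uniformly Lipschitz, so $\cC$ is compact for the uniform norm. The functional $\cA$ of \eqref{eq:area} is affine and continuous on $\cC$.

\begin{theorem}
\label{thm:ldp}
Fix $0<\rho_1<\cdots<\rho_r<1$, and consider levels $k_i$ with $k_i/N\to\rho_i$. Put $\mathbf{Q}=(Q_{k_1},\ldots,Q_{k_r})$ and
\begin{equation*}
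    I(j_1,\ldots,j_r)=\min\big\{\cA(j):j\in\cC,\ j(\rho_i)=j_i\text{ for all }i\big\},
\end{equation*}
with $I=\infty$ if there is no such $j$. For closed $\mathcal{F}\subset\mathbb{R}^r$ and open $\mathcal{O}\subset\mathbb{R}^r$,
\begin{align*}
    \limsup_{N\to\infty}\,\limsup_{T\to\infty}\frac1T\log\mathbb{P}\big(\mathbf{Q}(T)/T\in\mathcal{F}\big)&\le-\inf_{\mathcal{F}}I,\\
    \liminf_{N\to\infty}\,\liminf_{T\to\infty}\frac1T\log\mathbb{P}\big(\mathbf{Q}(T)/T\in\mathcal{O}\big)&\ge-\inf_{\mathcal{O}}I .
\end{align*}
The generating function $E_N(\theta)=\lim_{T\to\infty}T^{-1}\log\mathbb{E}\,e^{\theta\cdot\mathbf{Q}(T)}$ converges, for every $\theta\in\mathbb{R}^r$, to
\begin{equation}
    E(\theta)=\cE\Big(\sum_i\theta_iG_{\rho_i}\Big)=\max_{j\in\cC}\Big(\sum_i\theta_ij(\rho_i)-\cA(j)\Big).
    \label{eq:dual}
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{eq:scgf}, $E_N(\theta)=\Lambda_N[U]$ with $U_k=N\sum_i\theta_iG_{k_i/N}(k/N)$. Its convergence to $\cE(u)$, where $u=\sum_i\theta_iG_{\rho_i}$, follows from Theorem~\ref{thm:main}.

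Let $v=\conc(u+S)$ and $j\in\cC$. We use the symmetry of the Green function, and the identity $S=\int_0^1G_\rho\,d\rho/(\rho(1-\rho))$. They give
\begin{align*}
    \sum_i\theta_ij(\rho_i)-\cA(j)+(p-q)&=\int(u+S)\,d(-j'')\le\int v\,d(-j'')\\
    &=\int j\,d(-v'')\le\int J\,d(-v'')=2(p-q)\int_0^1v .
\end{align*}
Both inequalities are equalities if $j$ is obtained from $J$ by drawing a chord across each component of $\{v>u+S\}$. This proves \eqref{eq:dual}. As $I$ is convex and lower semicontinuous, it is the Legendre transform of $E$.

For fixed $N$ the function $E_N$ is finite and analytic. By the G\"artner--Ellis theorem, $\mathbf{Q}(T)/T$ satisfies a large deviation principle whose rate $I_N$ is the Legendre transform of $E_N$. Pointwise convergence of finite convex functions on $\mathbb{R}^r$ implies $\Gamma$-convergence of their Legendre transforms \cite[Theorems 7.17 and 11.34]{RockafellarW98}. So $I_N$ $\Gamma$-converges to $I$. The $I_N$ are also uniformly coercive, because $E_N$ is bounded on the unit ball uniformly in $N$. Hence $\liminf_N\inf_{\mathcal{F}}I_N\ge\inf_{\mathcal{F}}I$ and $\limsup_N\inf_{\mathcal{O}}I_N\le\inf_{\mathcal{O}}I$.
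\end{proof}

\begin{example}
Take $r=1$. For $\theta\ge0$ we have $E(\theta)=\theta J(\rho)$. For $\theta<0$, the potential $\theta G_\rho$ is of the form \eqref{eq:u0}, with a single interval determined by $B/A=e^{-\theta}$ and $(1+B)/(1+A)=e^{-\theta\rho}$. By \eqref{eq:match}, $E(\theta)$ equals
\begin{equation*}
    e(\theta,\rho)=-(p-q)(\beta-\alpha)=-(p-q)\frac{(1-e^{\theta\rho})(1-e^{\theta(1-\rho)})}{1-e^\theta}.
\end{equation*}
This is the single-species formula known from \cite{DerridaL98,BodineauD06}. The optimal profile is $J$ with a chord drawn across $[\alpha,\beta]$.
\end{example}

When all the currents are biased downwards, the levels gather into groups, and each group behaves as a single species.

\begin{corollary}
\label{cor:blocks}
Suppose that $\theta_i<0$ for all $i$. For $\mathcal{B}\subset\{1,\ldots,r\}$ put $\theta_{\mathcal{B}}=\sum_{i\in\mathcal{B}}\theta_i$ and $\rho_{\mathcal{B}}=\sum_{i\in\mathcal{B}}\theta_i\rho_i/\theta_{\mathcal{B}}$. Then
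\begin{equation*}
    E(\theta)=\max\sum_{\mathcal{B}}e(\theta_{\mathcal{B}},\rho_{\mathcal{B}}),
\end{equation*}
where the maximum is over partitions of $\{1,\ldots,r\}$ into blocks of consecutive indices.
\end{corollary}
\begin{proof}
Given a partition, let $c_{\mathcal{B}}$ be the line containing the optimal chord for $(\theta_{\mathcal{B}},\rho_{\mathcal{B}})$. Take $j=\min(J,\min_{\mathcal{B}}c_{\mathcal{B}})$ in \eqref{eq:dual}. Then $\cA(j)\le\sum_{\mathcal{B}}\cA(\min(J,c_{\mathcal{B}}))$, and $\sum_{i\in\mathcal{B}}\theta_ij(\rho_i)\ge\theta_{\mathcal{B}}c_{\mathcal{B}}(\rho_{\mathcal{B}})$. This gives the lower bound on $E$.

Conversely, we saw that the maximum in \eqref{eq:dual} is attained by a profile made of disjoint chords of $J$. We group the $\rho_i$ that lie under the same chord, and leave the others as singletons. Each block then contributes at most $e(\theta_{\mathcal{B}},\rho_{\mathcal{B}})$.
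\end{proof}

\begin{example}
Take $r=2$ and $\theta_1,\theta_2<0$. Let $[\alpha_1,\beta_1]$ and $[\alpha_2,\beta_2]$ be the intervals of the two levels taken separately. As long as $\beta_1<\alpha_2$, equation \eqref{eq:match} gives
\begin{equation*}
    E=e(\theta_1,\rho_1)+e(\theta_2,\rho_2).
\end{equation*}
The two currents then fluctuate independently on this scale, although they are carried by the same exchanges. At $\beta_1=\alpha_2$, the single chord across $[\alpha_1,\beta_2]$ gives the same value of $E$, with strictly smaller currents at both $\rho_1$ and $\rho_2$. So $E$ is not differentiable there, and the two levels lock together in a first order transition.
\end{example}

\appendix

\section{Calculation of the determinant bound}
\label{app:det}

We prove Proposition~\ref{prop:long}. Fix $1\le k<N$ and write $\rho=k/N$. Let $\pa_j$ and $\pb_j$ be the coefficients of $\pa$ and $\pb$. Choose $z_0>0$ outside $t^{\mathbb{Z}}\cup t^{\mathbb{Z}}\pa_0/\pb_0$; if $t\to0$, take $z_0=2$. We will bound $\det(\Lax_f-\gamma)$ for $\gamma=zt^k$ with $|z|=z_0$. Constants are uniform in $z$, $k$ and $N$, and also in $t$ when $t\to0$.

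\medskip\noindent\emph{Reduction to an $n\times n$ determinant.}
The map $\mathsf{D}P=\pa(w)P(tw)-\gamma\,\pb(w)P(w)$ sends $V$ to the polynomials of degree less than $N+n$. Modulo $F$ it equals $\pb(X)(\Lax_f-\gamma)$. We complete its matrix in the monomial basis by $n$ further columns, in two ways. With the columns $w^jF$, $0\le j<n$, we get
\begin{equation*}
    \big|\det[\,\mathsf{D}\mid w^jF\,]\big|=\prod_i(1+B_i)^N\,|\det(\Lax_f-\gamma)| .
\end{equation*}
With the columns $w^{k+j}$, the determinant splits into two triangular blocks, and
\begin{equation*}
    \big|\det[\,\mathsf{D}\mid w^{k+j}\,]\big|=\prod_{j<k}|\pa_0t^j-\gamma\pb_0|\prod_{k\le j<N}|t^j-\gamma|
    \le K\,t^{\binom k2}|\gamma|^{N-k}\prod_iA_i^k .
\end{equation*}
A functional $w^{k+l}\mapsto m_l$ annihilates the image of $\mathsf{D}$ if
\begin{equation}
    \sum_{j=0}^n(\pa_jt^l-z\pb_j)\,m_{l+j}=0,\qquad l\in\mathbb{Z}.
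    \label{eq:rec}
\end{equation}
By the choice of $z_0$, the extreme coefficients of this recurrence do not vanish. Let $m^{(0)},\ldots,m^{(n-1)}$ be the solutions with $m^{(h)}_l=\delta_{hl}$ for $0\le l<n$. The ratio of the first determinant to the second is $\det\mathsf{B}$, where
\begin{equation*}
    \mathsf{B}_{hj}=\sum_l\binom{N}{k+l-j}m^{(h)}_l,\qquad0\le h,j<n .
\end{equation*}

\medskip\noindent\emph{Solutions of the recurrence.}
For large positive and large negative $l$ respectively, \eqref{eq:rec} is solved by
\begin{align*}
    \phi_i^+(l)&=\sum_{\nu\ge0}d^+_\nu\,(B_it^\nu)^l,& d^+_0&=1,& \frac{d^+_{\nu+1}}{d^+_\nu}&=\frac{\pa(B_it^\nu)}{z\,\pb(B_it^{\nu+1})},\\
    \phi_i^-(l)&=\sum_{\nu\ge0}d^-_\nu\,(A_it^{-\nu})^l,& d^-_0&=1,& \frac{d^-_{\nu+1}}{d^-_\nu}&=\frac{z\,\pb(A_it^{-\nu})}{\pa(A_it^{-\nu-1})}.
\end{align*}
Our assumption on $t$ makes these ratios bounded. Hence $\phi_i^+(l)=B_i^l(1+O(t^l))$ for $l\ge l_0$, and $\phi_i^-(l)=A_i^l(1+O(t^{-l}))$ for $l\le-l_0$, where $l_0$ is a fixed large integer.

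The values $m_l^{(h)}$ with $|l|\le l_0+n$ are bounded. The $A_i$ are distinct, and so are the $B_i$. Inverting a matrix close to a Vandermonde matrix, we see that each $m^{(h)}$ is a bounded combination of the $\phi_i^+$ for $l\ge l_0$, and of the $\phi_i^-$ for $l\le-l_0$.

\medskip\noindent\emph{The estimate.}
It follows that $\mathsf{B}$ is a sum of a bounded number of rank one matrices. There is one for each $\phi_i^+$, one for each $\phi_i^-$, and one for each $l$ with $|l|<l_0$. We use the identity $\sum_l\binom{N}{k+l-j}x^l=x^je^{N\psi(x)}$. Up to a fixed power of $N$, it bounds the entries of these matrices by
\begin{equation*}
    e^{N\psi(\max(B_i,w_k))},\qquad e^{N\psi(\min(A_i,w_k))},\qquad e^{N\psi(w_k)},
\end{equation*}
respectively. By the Cauchy--Binet formula, $|\det\mathsf{B}|$ is at most a fixed power of $N$ times the product of the $n$ largest of these bounds.

The only bounds that exceed the minimum $e^{N\psi(w_k)}$ come from the $A_i<w_k$ and the $B_i>w_k$. If $w_k$ lies in none of the intervals $(A_i,B_i)$, there are $n$ of them, and for each $i$ we have the larger of $\psi(A_i)$ and $\psi(B_i)$. If $w_k\in(A_i,B_i)$, there are $n+1$ of them. By the monotonicity of $\psi$ on either side of $w_k$, the smallest then comes from $A_i$ or $B_i$. Since $\psi(A_i)=S_{\alpha_i}(\rho)$ and $\psi(B_i)=S_{\beta_i}(\rho)$, in both cases
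\begin{equation*}
    \log|\det\mathsf{B}|\le N\sum_i\max\big(S_{\alpha_i}(\rho),S_{\beta_i}(\rho)\big)+O(\log N).
\end{equation*}

By Jensen's formula, $|\gamma_0\cdots\gamma_{k-1}|\,(z_0t^k)^{N-k}$ is at most the maximum of $|\det(\Lax_f-\gamma)|$ on the circle $|\gamma|=z_0t^k$. Collecting the bounds, we obtain
\begin{equation*}
    \sum_{j<k}\log\frac{|\gamma_j|}{t^j}\le N\sum_i\Big(\max\big(S_{\alpha_i}(\rho),S_{\beta_i}(\rho)\big)+\rho\log A_i-\log(1+B_i)\Big)+O(\log N).
\end{equation*}
The sum over $i$ vanishes at $\rho=0$. At $\rho=1$ it equals $\log f(-1)$, while $\sum_{j<N}\log(|\gamma_j|/t^j)=N\log f(-1)$ exactly. Subtracting $k\log f(-1)$ from both sides gives $U_k\le Nu_0(k/N)+O(\log N)$. \qed

\section{A single level with positive bias}
\label{app:oneblock}

We prove \eqref{eq:positive} by the standard one-block argument \cite{KipnisL99}. Only one level $k$ is involved, with $k/N\to\rho$. We may therefore work with its configurations $\eta\in\{0,1\}^N$, and with the evenly deformed rates $pe^{\theta/N}$ and $qe^{-\theta/N}$. Let $\kappa$ be the sum of these rates, so that $\kappa-p-q=(p-q)\theta/N+O(N^{-2})$.

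The Perron--Frobenius eigenvalue is at most the largest eigenvalue of the symmetric part of the matrix. Let $\Psi$ be the positive unit eigenvector for the latter. It is translation invariant. Put $\mu=\Psi^2$, and let $\eta'$ be $\eta$ with sites $1$ and $2$ exchanged. On a ring the patterns $10$ and $01$ occur equally often, so this largest eigenvalue is
\begin{equation*}
    N(\kappa-p-q)\,\mu(\eta_1=1,\eta_2=0)-\frac{N\kappa}{2}\sum_{\eta_1=1,\,\eta_2=0}\big(\Psi(\eta)-\Psi(\eta')\big)^2 .
\end{equation*}
Testing with the constant vector shows that it is bounded below, so the last sum is $O(1/N)$. Any local limit of $\mu$ is thus translation invariant and invariant under exchanges of neighbouring sites. By de Finetti's theorem it is a mixture of Bernoulli measures, and its mean density is $\rho$. Concavity then gives $\limsup_N\mu(\eta_1=1,\eta_2=0)\le\rho(1-\rho)$, which proves \eqref{eq:positive}. \qed

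\end{document}
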